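\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,a4wide,hyperref}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{proposition}[lemma]{Proposition}
\newcommand{\Fb}{\overline{\mathbb F}_p}
\newcommand{\PP}{\mathbf P}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\td}{td}
\DeclareMathOperator{\dir}{dir}

\begin{document}
\title{Counting torsion points on the line $x+y=1$\\ in positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\paragraph{Abstract:} Let $c(T)$ be the number of points of multiplicative order at most $T$ on the line $x+y=1$ over $\Fb$. Fink conjectured that $c(T)\ll T$ for $p=2$, and Schefer proved $c(T)\ll T^{3/2}$. We show for every $p$ that $c(T)=T^{1+o(1)}$ and that $c(T)/T$ is unbounded. So the conjectured exponent is correct, while the conjectured bound is false. The same exponent holds for Fermat curves and for all other curves satisfying a trinomial equation with nonconstant terms.

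\section{Introduction}
\paragraph{Main results.} Let $p$ be a prime. Every point of the torus $\mathbb G_m^N(\Fb)$ has finite order. For a subvariety $\mathcal Y$ and $T\ge1$, let $\mathcal Y_T$ be the set of its points of order at most $T$. We put
$$\mathcal C=\{(x,y)\in\mathbb G_m^2(\Fb):x+y=1\},\qquad c(T)=\#\mathcal C_T.$$

Fink studied $c(T)$ for $p=2$ in his master thesis, which we quote from \cite{Sch}. He proved $T/2-2\le c(T)=o(T^2)$, and his computations led him to conjecture $c(T)\ll T$. Schefer \cite[Theorems 1.1 and 1.6]{Sch} showed for all $p$ that $c(T)\le16T^{3/2}$, and that $\#\mathcal Y_T\gg T$ for every curve $\mathcal Y$ and large $T$. This confines the exponent of growth, if there is one, to $[1,3/2]$. Our main result determines it.

\begin{theorem}\label{thm:main}For every prime $p$ and every $\varepsilon>0$ we have $c(T)\ll_{p,\varepsilon}T^{1+\varepsilon}$ for all $T\ge1$.\end{theorem}

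The $\varepsilon$ cannot be removed, so Fink's conjecture fails in its literal form.

\begin{theorem}\label{thm:lower}For every prime $p$ we have $\limsup_{T\to\infty}c(T)/T=\infty$.\end{theorem}

Theorem \ref{thm:main} extends to Fermat curves and to all lines which are not cosets of subtori. More generally we have

\begin{corollary}\label{cor:tri}Let $\mathcal Y\subset\mathbb G_m^N(\Fb)$ be an irreducible curve. Suppose that $\alpha\mathbf x^{\mathbf u}+\beta\mathbf x^{\mathbf v}=1$ on $\mathcal Y$, where $\alpha,\beta\in\Fb^*$, $\mathbf u,\mathbf v\in\mathbb Z^N$ and $\mathbf x^{\mathbf u}$ is not constant on $\mathcal Y$. Then $\#\mathcal Y_T=T^{1+o(1)}$ as $T\to\infty$.\end{corollary}

Our method needs an equation with three terms, and we do not determine the exponent for other curves. The proof uses compactness and gives no explicit constant in Theorem \ref{thm:main}.

\paragraph{Overview of the proofs.} Let $Z_n$ be the set of points of order exactly $n$ on $\mathcal C$. When $n$ is small in terms of $p$, one has $\#Z_n\ll n^{2/3}$; see \cite{GV,CoZa}. For fixed $p$ this fails, for instance when $n+1$ is a power of $p$. We prove the square root bound
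\begin{equation}\label{eq:sqrt}\#Z_n\le T^{o(1)}\max\{n^{1/2},\,b(n)\}\qquad(n\le T),\end{equation}
where the weights $b(n)$ account for such exceptions and satisfy $\sum_{n\le T}b(n)\le T^{1+o(1)}$. The points of $Z_n$ give $n\#Z_n$ relations $gx+gy=g$ among $n$-th roots of unity. If there are many more than $n^{3/2}$, we glue them into long relations and find many roots of unity in small $\mathbb F_p$-subspaces. Here we use the solution of Marton's conjecture by Gowers, Green, Manners and Tao \cite{GGMT}, through an extension due to Cohen and Zakharov \cite{CZ}.

Summing \eqref{eq:sqrt} over all $n$ would only recover the exponent $3/2$, so we must also restrict the orders. Voloch \cite{Vol} proved that a point of degree $t$ over $\mathbb F_p$ has order at least $t^{2-o(1)}$. We show that the order exceeds every fixed power of $t$. Hence only $T^{o(1)}$ degrees occur, and we may fix $t$. Suppose first that $t$ is prime. Then $p^t-1$ has $O(t)$ prime factors, and all but $O(1)$ of them are $1$ modulo $t$. It follows that it has at most $T^{1/2+o(1)}$ divisors $n\le T$, and \eqref{eq:sqrt} gives the theorem.

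If $t$ has many prime factors, then $p^t-1$ may have far more divisors. The surplus comes from roots of unity which lie in large subfields $F$. We show that these cost nothing: in \eqref{eq:sqrt} one may replace $n^{1/2}$ by $m^{1/2}$, where $m$ counts the $n$-th roots of unity modulo $F^*$. For this we iterate a commuting square, as in Pl\"unnecke's graphs, and control each step by an incidence estimate for $F$-lines.

Theorem \ref{thm:lower} follows from the bound for Jacobi sums. We choose $T$ so that many different finite fields each contribute $\gg T$ points.

\paragraph{Organisation of the article.} After fixing notation, we bound the degree in Section \ref{sec:deg} and prove \eqref{eq:sqrt} in Section \ref{sec:add}. Section \ref{sec:lines} contains the incidence estimate, and Section \ref{sec:sub} the refinement of \eqref{eq:sqrt}. The last two sections prove the main results. The theorem of Cohen and Zakharov is stated for $p=2$, so an appendix proves the case we need for all $p$.

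\section{Notation}
The prime $p$ is fixed and implied constants may depend on it. The letter $\ell$ denotes a prime. For $n$ coprime to $p$, let $\mu_n\subset\Fb^*$ be the group of $n$-th roots of unity and $t(n)$ the order of $p$ modulo $n$. If $(x,y)\in Z_n$, then $\mathbb F_p(x)=\mathbb F_p(\mu_n)$ has degree $t(n)$. We write $\pi_V$ for reduction modulo an $\mathbb F_p$-subspace $V$.

Random variables take finitely many values. We write $H$ for entropy and $I$ for mutual information. By $\PP(X|W)$ we mean the conditional probability of the observed value of $X$ given the observed value of $W$; it is itself a random variable. A \emph{copy of $X$ over $W$} is a variable $X'$ such that $X,X'$ are independent and identically distributed given $W$. We use two standard facts repeatedly.
\begin{enumerate}
\item[(E1)] If $S$ is a function of $X$ and also of $Y$, then $H(S)\le H(X)+H(Y)-H(X,Y)$.
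\item[(E2)] If $Y_1,\dots,Y_k$ are independent given $(X,W)$, then $I(X;Y_1,\dots,Y_k|W)\le\sum_iI(X;Y_i|W)$.
\end{enumerate}

In Sections \ref{sec:add} to \ref{sec:sum}, all objects depend on $T$, which tends to infinity along a sequence, and $n\le T$. The sequence is arbitrary. So we may pass to subsequences, and the resulting estimates are uniform. In these sections \emph{entropies are taken to base $T$}, and $\lg x=\log x/\log T$.

For finite sets $E\subset\mathbb N$ and $Y\subset\Fb^*$, let $\rk_E(Y)$ be the rank of the matrix $(y^e)_{y\in Y,e\in E}$. Let $E_n$ be the image of $E$ in $\mathbb Z/n\mathbb Z$.

\begin{lemma}\label{lem:rank}
\begin{enumerate}
\item[(i)] We have $\rk_E(YY')\le\rk_E(Y)\rk_E(Y')$.
\item[(ii)] If $Y\subset\mu_n$, then $\#Y\le(n/\#E_n)\rk_E(Y)$.
\item[(iii)] If each element of $E$ is a sum of $k$ powers of $p$, and $Y$ lies in an affine $\mathbb F_p$-subspace of dimension $r$, then $\rk_E(Y)\le\binom{r+k}{k}$.
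\end{enumerate}\end{lemma}
\begin{proof}The row of $yy'$ is the entrywise product of the rows of $y$ and $y'$, which gives (i). For (ii), choose $\#Y$ exponents modulo $n$ whose columns are independent. Every translate of this set has the same property, and some translate contains at least $\#Y\#E_n/n$ elements of $E_n$. In (iii), each $y^e$ is a polynomial of degree at most $k$ in the $r$ coordinates of $y$.\end{proof}

\section{Degree and order}\label{sec:deg}
In this section we show that only $T^{o(1)}$ degrees occur in $\mathcal C_T$.

\begin{proposition}\label{prop:deg}For each $\delta>0$ there are only finitely many $n$ with $Z_n\ne\emptyset$ and $t(n)\ge n^{4\delta}$.\end{proposition}

We use the following theorem of Bourgain \cite{Bou}.

\begin{theorem}\label{thm:Bou}For each $\delta>0$ there is $\delta'>0$ with the following property. If $q\ge2$, $S<(\mathbb Z/q\mathbb Z)^*$, $\#S\ge q^\delta$ and $(a,q)=1$, then $\left|\sum_{s\in S}e^{2\pi ias/q}\right|\ll_\delta q^{-\delta'}\#S$.\end{theorem}

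We identify $\langle p\rangle<(\mathbb Z/n\mathbb Z)^*$ with the Galois group of $\mathbb F_p(\mu_n)$.

\begin{lemma}\label{lem:S}Suppose that $Z_n\ne\emptyset$ and $t(n)\ge n^{4\delta}$. Then there are a subgroup $S<\langle p\rangle$ and a divisor $m\ge n^\delta/2$ of $n$, coprime to $n/m$, such that
\begin{enumerate}
\item[(i)] $(s-1)(s'-1)\equiv0\pmod{n/m}$ for all $s,s'\in S$;
\item[(ii)] for every $m'\mid m$ the image of $S$ modulo $m'$ has at least $m'^\delta$ elements.
\end{enumerate}\end{lemma}
\begin{proof}Let $b^2$ be the largest square dividing $t(n)$ and let $G=\langle p^{2b}\rangle$. Then $\#G\ge n^{2\delta}/2$. If $\ell^a\|n$, the $\ell$-part of $t(\ell^a)$ divides $\ell^{a-1}$, so the $\ell$-part of the order of $G$ modulo $\ell^a$ divides $\ell^{\lfloor a/2\rfloor}$. Hence every $s\in G$ which is $1$ modulo $\ell$ is $1$ modulo $\ell^{\lceil a/2\rceil}$. For $\ell=2$ we use here that $s$ is a square.

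Choose $n_0\mid n$ to maximize $n_0^\delta\#S$, where $S=\{s\in G:s\equiv1\bmod n_0\}$. Let $m$ be the largest divisor of $n$ coprime to $n_0$. Then (i) holds, and comparing $n_0$ with $n_0m'$ gives (ii). Comparing $n_0$ with $1$ gives $\#S\ge n^\delta/2$.

It remains to see that $S$ injects modulo $m$. Let $s\in S$ be $1$ modulo $m$ and let $(x,y)\in Z_n$. As $n\mid(s-1)^2$, both $\xi=x^{s-1}$ and $\eta=y^{s-1}$ are fixed by $s$. Also $\xi x+\eta y=1$. So either $\xi=\eta=1$ or $x=(1-\eta)/(\xi-\eta)$. In both cases $s$ fixes $x$, and so $s=1$.\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:deg}]Suppose there are infinitely many such $n$. For each of them choose $P=(x,y)\in Z_n$, and $S,m$ as in Lemma \ref{lem:S}. Fix $k\ge3/\delta'$. For independent uniform $s_i\in S$, any signs and any $a$, Fourier inversion and Theorem \ref{thm:Bou} give
\begin{equation}\label{eq:equi}\Pr[\pm s_1\pm\dots\pm s_k\equiv a\bmod m]\ll\frac1m\sum_{m'\mid m}m'^{-2}\ll\frac1m.\end{equation}

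Take the ultraproduct along a nonprincipal ultrafilter, keeping the names $P$ and $S$. Then $S$ acts by field automorphisms and carries the Loeb probability measure. Tensoring the ultraproducts of the $\mu_m\subset\mu_n$ with $\mathbb Q$ gives vector spaces $M_0\subset M$, written additively. The space $M_0$ has an $S$-stable complement.

All subspaces $U$ below have finite dimension. Let $\td U$ be the transcendence degree over $\mathbb F_p$ of the field generated by representatives of a basis of $U$. This function is $S$-invariant and submodular. Put
$$\kappa=\inf_{0\ne U\subset M_0}\frac{\td U}{\dim U},\qquad e(U)=\td U-\kappa\dim U.$$
For $U,U'\subset M_0$ we have $e(U)\ge0$ and $e(U+U')+e(U\cap U')\le e(U)+e(U')$. Moreover
\begin{equation}\label{eq:null}\{s\in S:sU\cap U'\ne0\}\text{ has measure zero.}\end{equation}
Indeed, this set lies in countably many cosets of stabilizers of elements of infinite order. These stabilizers have infinite index by Lemma \ref{lem:S}(ii).

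\emph{Step 1: $\kappa>0$.} Let $u_1,\dots,u_h$ represent a basis of $U\subset M_0$ and let $d=\td U$. The $B^h$ monomials in the $u_i$ with exponents in $[0,B)$ are distinct and span an $\mathbb F_p$-space of dimension $O_U(B^d)$. For each $B$ this also holds in almost every factor. Apply Lemma \ref{lem:rank}(ii) and (iii) there, with $E$ representing the sums of $k$ elements of $S$. Since $\#E_m\gg m$ by \eqref{eq:equi}, we get $B^h\ll_UB^{dk}$. Thus $\kappa\ge1/k$.

\emph{Step 2: $\kappa<1$.} As $m\to\infty$, one of $x,y$ has a nonzero component in $M_0$. By \eqref{eq:null} we can choose $s_1,\dots,s_9$ and then $s_1',\dots,s_9'$ in $S$ so that the images of this component under the $s_is_j'$ are independent. So the span $U\subset M$ of the coordinates of the points $P^{s_is_j'}$ has dimension at least $81$. If $x_1,\dots,x_d$ are algebraically independent, then the $x_i$ and $1-x_i$ are multiplicatively independent. Hence $\td U\le\frac12\dim U$. By Lemma \ref{lem:S}(i), the coordinates of $P^{(s_i-s_1)(s_j'-s_1')}$ lie in $M_0$. So $U$ is spanned modulo $M_0$ by the coordinates of $17$ points, and
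$$\dim(U\cap M_0)\ge\dim U-34>\tfrac12\dim U\ge\td(U\cap M_0).$$

\emph{Step 3: if $U_1,U_2,U_3\subset M_0$ satisfy $e(U_i)\le\Delta$, then}
\begin{equation}\label{eq:dist}h:=\dim\bigl(U_1\cap(U_2+U_3)\bigr)-\dim(U_1\cap U_2+U_1\cap U_3)\ll_\kappa\Delta.\end{equation}
Let $W=\sum_{i<j}U_i\cap U_j$. Choose a basis $a_1,\dots,a_h$ of $U_1\cap(U_2+U_3)$ modulo $U_1\cap U_2+U_1\cap U_3$. Write $a_i+b_i+c_i=0$ with $b_i\in U_2$ and $c_i\in U_3$. By the modular law, the $2h$ vectors $a_i,b_i$ are independent modulo $W$. For the same reason $W+\langle a_i\rangle$, $W+\langle b_i\rangle$ and $W+\langle c_i\rangle$ are the three spaces $W+U_i\cap(U_j+U_l)$. So $W$, these three spaces and their sum all have $e=O(\Delta)$.

After clearing denominators we get points $\mathbf a,\mathbf b,\mathbf c\in\mathbb G_m^h$ with $\mathbf{abc}=\mathbf1$. Let $k_0$ be the algebraic closure of the field generated by $W$. Over $k_0$, each of these points has transcendence degree $\kappa h+O(\Delta)$, and $(\mathbf a,\mathbf b)$ has $2\kappa h+O(\Delta)$. So the locus $Y$ of $\mathbf a$ over $k_1=\overline{k_0(\mathbf b)}$ has dimension $d=\kappa h+O(\Delta)$. Let $(\mathbf a',\mathbf c')$ be an independent conjugate of $(\mathbf a,\mathbf c)$ over $k_1$. Since $\mathbf a/\mathbf a'=\mathbf c'/\mathbf c$, submodularity over $k_0$ gives
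$$\dim\overline{Y/Y}\le\td_{k_0}(\mathbf a,\mathbf a')+\td_{k_0}(\mathbf c,\mathbf c')-\td_{k_0}(\mathbf a,\mathbf a',\mathbf b)\le\kappa h+O(\Delta).$$

The tropicalization of $Y$ for the trivial valuation is a rational fan of dimension $\dim Y$, and tropicalization commutes with products and monomial maps; see \cite{BG} and \cite[Chapter 3]{MS}. Take a cone $\sigma$ of dimension $d$ in this fan. Let $d'$ be the dimension of the image of $Y$ under the characters in $\sigma^\perp\cap\mathbb Z^h$, a lattice of rank $h-d$. Some cone $\sigma'$ has dimension $d'$ modulo the span of $\sigma$. As $\sigma-\sigma'$ lies in the tropicalization of $\overline{Y/Y}$, we get $d+d'\le\dim\overline{Y/Y}$. So $d'=O(\Delta)$.

On the other hand, adjoin to $W+\langle b_i\rangle$ the values of these characters at $\mathbf a$. This raises the dimension by $h-d$ and the transcendence degree by $d'$. Since $e\ge0$, we have $d'\ge\kappa(h-d)-O(\Delta)$. Thus $\kappa(1-\kappa)h=O(\Delta)$, which proves \eqref{eq:dist}.

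\emph{Step 4.} Choose $0\ne U\subset M_0$ with $e(U)\le\varepsilon\dim U$. In each factor, take a uniformly random solution in $S$ of
$$s_1-s_2+\dots-s_{2k+2}\equiv0\pmod m.$$
The congruence has probability at least $1/m$ by Cauchy--Schwarz. It has probability $O(1/m)$ given any two variables, by \eqref{eq:equi}. So each $s_i/s_1$ with $i>1$ has bounded density on $S$. By \eqref{eq:null} there is a solution in the ultraproduct with $s_1U\cap s_iU=0$ for all $i>1$. But $s_1U\subset\sum_{i>1}s_iU$. Adding the summands one at a time and using \eqref{eq:dist}, we find $\dim U\ll_{k,\kappa}\varepsilon\dim U$. This is false for small $\varepsilon$.\end{proof}

\section{Additive relations among roots of unity}\label{sec:add}
We first define the weights $b(n)$. Put $w=\lceil\sqrt{\log\log T}\rceil$ and $\nu=\lceil\log T/\log w\rceil$. From now on
$$E=\Bigl\{\sum_{0\le i<\nu}p^{iw+a_i}:0\le a_i<w\Bigr\},\qquad b(n)=n/\#E_n.$$
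Since $\nu=o(\log T)$, Lemma \ref{lem:rank}(iii) shows that $\rk_E(Y)\le T^{o(1)}$ whenever $Y$ lies in an affine subspace with $T^{O(1)}$ elements.

\begin{lemma}\label{lem:b}We have $\sum_{n\le T}b(n)\le T^{1+o(1)}$.\end{lemma}
\begin{proof}By Cauchy--Schwarz, $1/\#E_n$ is at most the proportion of pairs $(e,e')\in E^2$ with $n\mid e-e'$. The diagonal has proportion $w^{-\nu}\le1/T$. A nonzero difference has size $T^{O(w)}$, so it has at most $\exp(O(w\log T/\log\log T))=T^{o(1)}$ divisors. Hence $\sum_{n\le T}1/\#E_n\le T^{o(1)}$.\end{proof}

The next lemma uses conditional copies in the manner of the entropic Balog--Szemer\'edi--Gowers theorem \cite{Tao}.

\begin{lemma}\label{lem:absorb}Fix $\varepsilon>0$. Let $X,A$ be random elements of $\Fb$, where $A$ takes $T^{O(1)}$ values. Then there is a random affine $\mathbb F_p$-subspace $\mathcal V\ni X$ with $\#\mathcal V\le T^{O_\varepsilon(1)}$ and
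$$I(X;\mathcal V)\le2I(X;A)+2I(X;A+X)+\varepsilon.$$\end{lemma}
\begin{proof}Let $A'$ be a copy of $A$ over $X$, and $X_0$ a copy of $X$ over $(A,A')$. Put $B=A+X$ and $B'=A'+X$. Given $X_0$, the variables $A,A'$ are independent and identically distributed. So Proposition \ref{prop:CZ} gives a subspace $V$ of size $T^{O_\varepsilon(1)}$, determined by $X_0$, with $H(\pi_VA|A-A',X_0)\le\varepsilon$. As $A-A'=B-B'$, we get $H(\pi_VX|B,B',X_0)\le\varepsilon$. For $\mathcal V=X+V$ it follows that
\begin{align*}H(X|\mathcal V)+\varepsilon&\ge H(X|B,B',X_0)=H(X,A,A'|X_0)-H(B,B'|X_0)\\
&\ge2H(A|X)+H(X|A,A')-2H(B)\ge H(X)-2I(X;A)-2I(X;B).\end{align*}
The last step uses (E2) and $H(A|X)=H(B|X)$.\end{proof}

\begin{proposition}\label{prop:add}Let $X$ be a random element of a set $\mathcal X\subset\mu_n$. Let $A$ be a random element of $\Fb$ taking $T^{O(1)}$ values. Then
$$H(X|A)+H(X|A+X)\le\max\{\lg\#\mathcal X,\,2\lg b(n)\}+o(1).$$\end{proposition}
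\begin{proof}Replace $\mathcal X$ by $\mathcal X\cup-\mathcal X$, a subset of the group $\Gamma=\pm\mu_n$. For even $j$ let $r_j$ be the number of solutions of $x_1+\dots+x_j=0$ in $\mathcal X$. We pass to a subsequence along which all limits below exist. Put $\xi=\lim\lg\#\mathcal X$, $\beta=\lim\lg b(n)$ and $e_j=\lim\lg r_j$. The $e_j$ are superadditive, so $e_j/j$ converges to its supremum $\theta\le1$.

For even $j$, Fourier inversion and H\"older's inequality show that an equation $\sum_{i\le j}c_ix_i=c$ with all $c_i\ne0$ has at most $r_j$ solutions in $\mathcal X$. Hence for any fixed $j$
\begin{equation}\label{eq:holder}\text{such an equation has at most }T^{\theta j+1+o(1)}\text{ solutions.}\end{equation}

Consider the walk which starts at $A$ and alternately samples $A+X$ given $A$, and $A$ given $A+X$. Given the start, its first $2j$ steps have entropy $j(H(X|A)+H(X|A+X))$. The endpoint has entropy $O(1)$ and fixes their alternating sum. So \eqref{eq:holder} gives $H(X|A)+H(X|A+X)\le2\theta+o(1)$. It therefore suffices to prove
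\begin{equation}\label{eq:theta}2\theta\le\max\{\xi,\theta+\beta\}.\end{equation}

Fix a small $\varepsilon>0$ and a large power of two $j$. Let $(X_1,\dots,X_j)$ be a uniformly random solution of $\sum X_i=0$. Its coordinates are exchangeable. The function $g(k)=\lim H(X_1|X_{k+1},\dots,X_j)$ is nondecreasing with values in $[0,1]$. So some power of two $k\in[2^{-1-1/\varepsilon}j,\,j/2]$ satisfies $g(k)-g(k/2)\le\varepsilon$. If $j$ is large enough, then also $k\ge1/\varepsilon$ and $e_j\ge\theta j-\varepsilon k$. Put $\mathbf X=(X_1,\dots,X_k)$ and $W=(X_{k+1},\dots,X_j)$.

\emph{Gluing two relations.} Let $W'$ be a copy of $W$ over $\mathbf X$. The $2(j-k)$ entries of $(W,-W')$ have sum zero, and
$$H(W,W')\ge H(W,W',\mathbf X)-H(\mathbf X|W)=2\lg r_j-H(\mathbf X)-H(\mathbf X|W).$$
As $e_{2(j-k)}\le2\theta(j-k)$, we obtain
\begin{equation}\label{eq:glue}H(\mathbf X)+H(\mathbf X|W)\ge(2\theta-2\varepsilon)k-o(1).\end{equation}

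\emph{Finding subspaces.} Let $A_1=X_2+\dots+X_{k/2}$. Then $A_1+X_1$ is determined by $X_{k/2+1},\dots,X_j$. By the choice of $k$, both $I(X_1;A_1|W)$ and $I(X_1;A_1+X_1|W)$ are at most $\varepsilon+o(1)$. Apply Lemma \ref{lem:absorb} for each value of $W$. We get $\mathcal V\ni X_1$ with $I(X_1;\mathcal V|W)\le5\varepsilon+o(1)$. There is $s_0=T^{o(1)}$ such that $\rk_E(\mathcal V\cap\Gamma)\le s_0$ for all values of $\mathcal V$.

\emph{Confining the ratios.} Let $M(s)$ be the largest size of a set $Y\subset\Gamma$ with $\rk_E(Y)\le s$. Some $s=s_0^{2^i}$ with $0\le i\le2/\varepsilon$ satisfies $M(s^2)\le T^\varepsilon M(s)$. Let $Y$ attain $M(s)$. By Lemma \ref{lem:rank}(i), the sets $YY$ and $Y(\mathcal V\cap\Gamma)$ have at most $T^\varepsilon\#Y$ elements. By Lemma \ref{lem:rank}(ii), applied to $Y\cap\mu_n$ and $-Y\cap\mu_n$, we have $\#Y\le T^{\beta+o(1)}$. Ruzsa's triangle inequality gives
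$$\#(Y/Y)\le\#(YY)^2/\#Y\le T^{\beta+2\varepsilon+o(1)}.$$
Let $Y_1,\dots,Y_k$ be uniform on $Y$ and independent of each other and of all other variables. Then
$$I(X_1;X_1Y_1|W)\le I(X_1;\mathcal V|W)+H(X_1Y_1|W,\mathcal V)-\lg\#Y\le6\varepsilon+o(1),$$
and by symmetry the same bound holds for each index $i\le k$. Let $\mathbf X'$ be a copy of $\mathbf X$ over $(W,X_1Y_1,\dots,X_kY_k)$. By (E2) and \eqref{eq:glue},
$$H(\mathbf X,\mathbf X')\ge H(\mathbf X)+H(\mathbf X|W,X_1Y_1,\dots,X_kY_k)\ge(2\theta-8\varepsilon)k-o(1).$$

The ratios $\gamma_i=X_i'/X_i$ lie in $Y/Y$ and satisfy $\sum(\gamma_i-1)X_i=0$. We count the pairs $(\mathbf X,\mathbf X')$ in which exactly $k_1$ ratios differ from $1$. Choose first the ratios, then the $X_i$ with $\gamma_i=1$, and then the other $X_i$ using \eqref{eq:holder}. This gives at most
$$T^{(\beta+2\varepsilon)k_1+\xi(k-k_1)+\theta k_1+1+o(1)}$$
pairs. Hence $2\theta-8\varepsilon\le\max\{\xi,\theta+\beta+2\varepsilon\}+\varepsilon$, and \eqref{eq:theta} follows.\end{proof}

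To deduce \eqref{eq:sqrt}, let $(x,y)\in Z_n$ and $g\in\mu_n$ be uniform and independent, and put
\begin{equation}\label{eq:start}X=gx,\qquad A=gy.\end{equation}
Then $A+X=g$ and $H(X|A)=H(X|A+X)=\lg\#Z_n$. Now take $\mathcal X=\mu_n$ in Proposition \ref{prop:add}.

\section{Lines over a subfield}\label{sec:lines}
In this section and the next, $K=\mathbb F_p(\mu_n)$ and $F$ is a subfield such that $r=[K:F]$ is prime. We assume that $r\to\infty$ and $r\le T^{o(1)}$. Let $Q=\#F$. The class $\bar x\in K^*/F^*$ of an element $x\in\mu_n$ is called a \emph{direction}. The directions form a cyclic group, whose order we denote by $m$.

We embed $K$ into affine $r$-space over $\Fb$ by the $F$-linear coordinates $z_i=z^{Q^i}$, $0\le i<r$. A \emph{line} is a set $c+Fx$ with $c\in K$ and $x\in\mu_n$. We identify it with the algebraic line that it spans.

\begin{lemma}\label{lem:interp}There is $D\le T^{o(1)}$ such that for each direction $a$ some form $f_a(z_0,\dots,z_{r-1})$ of degree $D$ is nonzero at $a$ and vanishes at all other directions. In particular, a projective line contains at most $D+1$ directions.\end{lemma}
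\begin{proof}Let $\zeta\in\mathbb C$ be a primitive $r$-th root of unity. Since $m\mid(Q^r-1)/(Q-1)$, the rule $\zeta\mapsto Q$ defines a surjection $\mathbb Z[\zeta]\to\mathbb Z/m\mathbb Z$. We use the basis $1,\dots,\zeta^{r-2}$. By the pigeonhole principle, the kernel contains some $\alpha\ne0$ whose coefficients are at most $m^{1/(r-1)}$ in absolute value. Every class modulo $\alpha$ has a representative $\alpha\sum\theta_i\zeta^i$ with $|\theta_i|\le1/2$. So every residue modulo $m$ has the form $\sum_{i\le r-2}c_iQ^i$ with $|c_i|\le B:=\lfloor rm^{1/(r-1)}\rfloor$.

The character $z_1/z_0$ generates the dual of the group of directions. Hence every character equals some $\prod(z_{i+1}/z_i)^{c_i}$ with $|c_i|\le B$. The indicator function of $a$ is a linear combination of characters, as $p\nmid m$. Multiply it by $(z_0\cdots z_{r-1})^{2B}$ to get $f_a$, with $D=2rB\le T^{o(1)}$.\end{proof}

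The next lemma says roughly that lines cannot cross both in many points and in many directions. As in Dvir's work on Kakeya sets \cite{Dvi}, the proof looks at leading coefficients along lines.

\begin{lemma}\label{lem:cross}Fix $\eta>0$. Let $\Lambda,\Lambda'$ be random variables which determine lines $L,L'$ respectively, where $L$ takes $T^{O(1)}$ values. Let $C$ be a random point of $L\cap L'$. Then the event
$$\mathcal B:\qquad\PP(C|\Lambda)\le T^{-\eta}\quad\text{and}\quad\PP(\dir L|\Lambda')\le T^{-\eta}$$
has probability $o(1)$.\end{lemma}
\begin{proof}For a set $Y$ of points, let $\langle Y\rangle_N$ be the span of the evaluations at $Y$ in the dual of the space of polynomials of degree at most $N$. For a line this space has dimension $N+1$ and is spanned by any $N+1$ of its points.

Let $\mathcal L$ be a finite set of lines and $\mathcal L^a$ the set of those with direction $a$. Polynomials of degree at most $N$ which are invariant under translation in direction $a$ define functions on $\mathcal L^a$. Let $h_a(\mathcal L,N)$ be the dimension of this space of functions, and put $h(\mathcal L,N)=\sum_ah_a(\mathcal L,N)\le\#\mathcal L$. We claim that
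\begin{equation}\label{eq:hilb}\dim\Bigl\langle\bigcup\mathcal L^a\Bigr\rangle_N\le(N+1)h_a(\mathcal L,N),\qquad h(\mathcal L,N)\le\dim\Bigl\langle\bigcup\mathcal L\Bigr\rangle_{(D+1)(N+1)}.\end{equation}
For the first inequality, expand polynomials in a coordinate along $a$. For the second, let $g$ be invariant in direction $a$ and of degree at most $N$. Restrict $f_a^{N+1}g$ to a parametrized line $L$ and take the coefficient of degree $D(N+1)$. If $\dir L=a$, this is $g(L)$ times a nonzero constant. Otherwise it is zero, since the degree is at most $(D-1)(N+1)+N$. So these coefficient functionals span a space of dimension at least $h(\mathcal L,N)$.

Fix $k$ such that $L$ takes fewer than $T^{k\eta/4}$ values, and let $\mathcal L_k$ be the set of these values. Put $N_0=0$ and $N_i=(D+1)(N_{i-1}+1)$, so that $N_k\le T^{o(1)}$. We construct $\mathcal L_k\supset\dots\supset\mathcal L_0$ with
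\begin{equation}\label{eq:descent}\Pr[\mathcal B,\ L\in\mathcal L_i\setminus\mathcal L_{i-1}]=o(1),\qquad h(\mathcal L_{i-1},N_{i-1})\le T^{-\eta/4}h(\mathcal L_i,N_i).\end{equation}
Then $h(\mathcal L_0,0)<1$, so $\mathcal L_0$ is empty and the lemma follows.

Suppose that $\mathcal L_i$ is given and put $N=N_i$. Form a set $\mathcal R$ by selecting each direction independently with probability $\delta=T^{-\eta/2}$. Let $\Sigma=\sum_{a\in\mathcal R}\langle\bigcup\mathcal L_i^a\rangle_N$. By \eqref{eq:hilb} its expected dimension is at most $\delta(N+1)h(\mathcal L_i,N)$.

Fix a value of $\Lambda'$. Let $Y_a\subset L'$ be the set of values of $C$ which occur together with this value, the event $\mathcal B$ and $L\in\mathcal L_i^a$. Call $a$ \emph{exposed} if $\langle Y_a\rangle_N\not\subset\sum_{a'\in\mathcal R\setminus\{a\}}\langle Y_{a'}\rangle_N$. At most $N+1$ elements of $\mathcal R$ are exposed. Whether $a$ is exposed is independent of whether $a\in\mathcal R$. So the expected number of exposed directions is at most $(N+1)/\delta$. If $a$ is not exposed, then $\langle Y_a\rangle_N\subset\Sigma$. By the second condition in $\mathcal B$, the quantity
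$$\Pr[\mathcal B,\ L\in\mathcal L_i,\ \langle C\rangle_N\not\subset\Sigma]$$
therefore has expectation at most $(N+1)T^{-\eta}/\delta=o(1)$.

Fix $\mathcal R$ such that this quantity and $\dim\Sigma$ are at most three times their expectations. Let $\mathcal L_{i-1}=\{L\in\mathcal L_i:\langle L\rangle_N\subset\Sigma\}$. Any other line has at most $N$ points whose evaluation lies in $\Sigma$. By the first condition in $\mathcal B$, these points contribute probability at most $NT^{-\eta}$. This proves the first part of \eqref{eq:descent}. The second follows from $h(\mathcal L_{i-1},N_{i-1})\le\dim\Sigma$.\end{proof}

\section{The square root bound modulo a subfield}\label{sec:sub}
We now modify the pair \eqref{eq:start} until $X$ takes only about $m$ values, and then apply Proposition \ref{prop:add}.

\begin{definition}A random pair $(X,A)\in\mu_n\times K$ has type $(u,d)$ if $\PP(\bar X|A)\le T^{-u}$ and $\PP(\bar X|A+X)\le T^{-d}$ always hold.\end{definition}

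Note that $u\le\lg m$ for any such pair.

\begin{lemma}\label{lem:step}Fix $\eta>0$. Let $(X,A)$ have type $(u,d)$ with $u+d\ge\lg m+2\eta$, where $A$ takes $T^{O(1)}$ values. Let $X'$ be a copy of $X$ over $A$. Then the pair $(X,A+X')$, conditioned on a suitable event, has a type $(u',d')$ with
$$u'\ge H(X|A+X')-o(1),\qquad u'+d'\ge u+d-o(1).$$\end{lemma}
\begin{proof}Put $B=A+X$, $B'=A+X'$ and $C=A+X+X'$. Let $\xi=-\lg\PP(\bar X|B')$ and $\xi'=-\lg\PP(\bar X'|B)$. Each of these exceeds $\lg m+s$ with probability at most $T^{-s}$. Given $(A,X)$, each value of $\bar X'$ has probability at most $T^{-u}$. Therefore $\PP(\bar X,\bar X'|B)\le T^{-u-d}$, that is,
\begin{equation}\label{eq:spread}\PP(\bar X|B,\bar X')\le T^{\xi'-u-d}.\end{equation}
With probability $1-o(1)$ the right side is at most $T^{-\eta}$.

Fix $0<\varepsilon\le\eta$. The lines $B'+FX$ and $B+FX'$ meet in $C$. Apply Lemma \ref{lem:cross} with $\Lambda=(B',\bar X)$, $\Lambda'=(B,\bar X')$ and $\varepsilon$ in place of $\eta$. Using also the symmetry between $X$ and $X'$, we find that with probability $1-o(1)$
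\begin{equation}\label{eq:rigid}\PP(X|B',\bar X)\ge T^{-\varepsilon}\quad\text{and}\quad\PP(X'|B,\bar X')\ge T^{-\varepsilon}.\end{equation}
As $X$ takes at most $T$ values, this gives $H(X|B')\le\mathbb E\xi+\varepsilon+o(1)$.

Since $(B,X')$ determines $C$, the ratio $\PP(\bar X|C)/\PP(\bar X|B,X')$ has expectation at most $1$. By Markov's inequality, \eqref{eq:rigid} and \eqref{eq:spread}, we have with probability $1-o(1)$
$$\PP(\bar X|C)\le T^\varepsilon\PP(\bar X|B,X')\le T^{2\varepsilon}\PP(\bar X|B,\bar X')\le T^{2\varepsilon+\xi'-u-d}.$$
By the tail bound for $\xi$ and $\xi'$, there is $v\ge\mathbb E\xi-\varepsilon$ such that $\max\{\xi,\xi'\}\in[v,v+\varepsilon]$ has probability $\gg_\varepsilon1$. By symmetry we may also require $\xi\ge\xi'$. So there is an event $\mathcal E$ of probability $c\gg_\varepsilon1$ on which
$$\PP(\bar X|B')\le T^{-v},\qquad\PP(\bar X|C)\le T^{3\varepsilon+v-u-d}.$$
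Repeatedly remove from $\mathcal E$ any value of $B'$ or of $C$ given which the current event has probability below $c/3$. In total we remove probability at most $2c/3$. After conditioning on what remains, the two bounds hold up to a factor $3/c$. Now let $\varepsilon$ tend to zero slowly.\end{proof}

\begin{proposition}\label{prop:sub}We have $\#Z_n\le T^{o(1)}\max\{m^{1/2},b(n)\}$.\end{proposition}
\begin{proof}Put $\rho=\lg\#Z_n$. We may assume that $2\rho\ge\lg m+3\eta$ for a fixed $\eta>0$.

Let $(x,y)\in Z_n$. Then $x\notin F$, so the elements $1-\lambda x$ with $\lambda\in F$ give distinct points of a projective line. By Lemma \ref{lem:interp}, at most $D+1$ points of $Z_n$ share the value of $\bar x$. The same holds for the direction of $x/y$, because $1+x/y=1/y\in\mu_n$. Hence the pair \eqref{eq:start} has type $(\rho-o(1),\rho-o(1))$.

Call this the first pair and iterate Lemma \ref{lem:step}. For each fixed $j$, the $j$-th pair $(X,A)$ has a type $(u_j,d_j)$ with $u_j+d_j\ge2\rho-o(1)$, and $A$ takes at most $T^j$ values. Also
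\begin{equation}\label{eq:mono}u_j\le H(X|A)\le H(X|A+X')\le u_{j+1}+o(1).\end{equation}
Fix $0<\varepsilon<1$. Since $u_j\le1$ and the harmonic series diverges, some $j=O_\varepsilon(1)$ satisfies $u_{j+1}-u_j\le\varepsilon^2/j$. We work with this pair, and write $u=u_j$ and $B=A+X$.

Next we condition on further samples to make $X$ almost independent of $A$, as in correlation rounding \cite{RT}. Let $W$ consist of $R=\lceil j/\varepsilon\rceil$ copies of $X$, independent of each other and of $X$ given $A$. The information about $A$ added by each successive copy is nonincreasing. So $I(X;A|W)\le H(A)/R\le\varepsilon$, and \eqref{eq:mono} gives
$$H(X|W)\le u+2\varepsilon+o(1).$$
By (E2) and \eqref{eq:mono} we also have
$$I(X;W|B)=I(A;W|B)\le R\bigl(H(X'|B)-H(X'|A)\bigr)\le2\varepsilon+o(1).$$
Therefore
\begin{equation}\label{eq:keep}H(X|A,W)+H(X|B,W)\ge2\rho-2\varepsilon-o(1).\end{equation}

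The law of $X$ given $W$ is an average of its laws given $A$, so $\PP(X|W)\le T^{-u}$ always. By the bound for $H(X|W)$ and Markov's inequality, the event $\PP(X|W)\ge T^{-u-\sqrt\varepsilon}$ has probability at least $1-2\sqrt\varepsilon-o(1)$. Conditioning on whether it occurs changes \eqref{eq:keep} by $o(1)$. Given $W$ and this event, $X$ lies in a set of at most $mT^{\sqrt\varepsilon}$ elements, and we apply Proposition \ref{prop:add}. Off the event we bound both entropies by $1$. This yields
$$2\rho\le\max\{\lg m,2\lg b(n)\}+O(\sqrt\varepsilon)+o(1),$$
and $\varepsilon$ is arbitrary.\end{proof}

\section{Summing over the orders}\label{sec:sum}
We split each order into a factor which has few possible values and a factor which can be absorbed into a subfield.

\begin{proof}[Proof of Theorem \ref{thm:main}]By Proposition \ref{prop:deg}, all $n\le T$ with $Z_n\ne\emptyset$ satisfy $t(n)\le T^{o(1)}$. So it suffices to bound the sum of $\#Z_n$ over the $n\le T$ with $t(n)=t$, for a given $t\le T^{o(1)}$. Fix $0<\varepsilon<1/4$ and let $\omega$ be the number of distinct primes dividing $t$.

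We define the \emph{heavy} divisors of $t$. If $\omega\le\log\log\log T$, all divisors are heavy. Otherwise let $\mathcal P$ be the set of the $\lceil\omega/2\rceil$ largest primes dividing $t$. Then $t'\mid t$ is heavy if it is divisible by at least $\varepsilon\#\mathcal P$ of them, and so $t'\ge\lceil\varepsilon\omega/2\rceil!$. Since $\sum_{t'\mid t}t'^{-\varepsilon}\le(1-2^{-\varepsilon})^{-\omega}$, we have in both cases
\begin{equation}\label{eq:heavy}\sum_{t'\text{ heavy}}t'^{-2\varepsilon}=o(\log T).\end{equation}

Let $n_1$ be the product of the prime powers $\ell^a\|n$ for which $t(\ell^a)$ is heavy. We claim that
\begin{equation}\label{eq:final}\#Z_n\le T^{\varepsilon+o(1)}\bigl(n_1^{1/2}+b(n)\bigr).\end{equation}
In the first case $n_1=n$, and we use \eqref{eq:sqrt}. In the second case, for $r\in\mathcal P$ let $m_r$ be the number of directions for $F=\mathbb F_{p^{t/r}}$. If $r\nmid t(\ell^a)$, then $\mu_{\ell^a}\subset F$. So $m_r$ divides the product of the $\ell^a\|n$ with $r\mid t(\ell^a)$. Averaging $\log m_r$ over $\mathcal P$, we find $r$ with $m_r\le n_1T^\varepsilon$. Since $\omega/2\le r\le t$, Proposition \ref{prop:sub} applies and gives \eqref{eq:final}.

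The primes $\ell$ with $t(\ell)=t'$ divide $p^{t'}-1$, so there are $O(t')$ of them. They are all $1$ modulo $t'$. Hence
$$\sum_{t(\ell)=t'}\ell^{-1/2-\varepsilon}\le\sum_{1\le h\ll t'}(ht')^{-1/2-\varepsilon}\ll t'^{-2\varepsilon}.$$
The sum of $\ell^{-a(1/2+\varepsilon)}$ over all $\ell$ and all $a\ge2$ converges. By \eqref{eq:heavy} and the Euler product, the sum of $n_1^{-1/2-\varepsilon}$ over all possible $n_1$ is therefore $T^{o(1)}$. Each $n_1$ arises from at most $T/n_1$ orders. So
$$\sum_{n\le T,\ t(n)=t}n_1^{1/2}\le T\sum_{n_1\le T}n_1^{-1/2}\le T^{1+\varepsilon+o(1)}.$$
Together with \eqref{eq:final} and Lemma \ref{lem:b}, this gives $c(T)\le T^{1+2\varepsilon+o(1)}$.\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:tri}]The map $\mathbf x\mapsto(\alpha\mathbf x^{\mathbf u},\beta\mathbf x^{\mathbf v})$ from $\mathcal Y$ to $\mathcal C$ has fibres of bounded size. It sends $\mathcal Y_T$ into $\mathcal C_{gT}$, where $g$ is the order of $(\alpha,\beta)$. So the upper bound follows from Theorem \ref{thm:main}. The lower bound is \cite[Theorem 1.6]{Sch}.\end{proof}

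\section{Lower bounds}
A field with $q>T$ elements contributes $\gg T$ points if $q-1$ has enough divisors of size about $q/T$. We arrange this for many fields at once.

\begin{proof}[Proof of Theorem \ref{thm:lower}]Let $q$ be a power of $p$ and let $k\mid q-1$. By the bound for Jacobi sums, the number of points of $\mathcal C$ whose order divides $(q-1)/k$ is $q/k^2+O(\sqrt q)$, with an absolute constant. Subtract the corresponding numbers for the divisors $k\ell$ of $q-1$. Since $\sum_\ell\ell^{-2}<1/2$, we get
\begin{equation}\label{eq:jac}\#Z_{(q-1)/k}\ge\frac q{2k^2}-O(\sqrt q\log q).\end{equation}

Fix $J$. Define $j_1=1$, $L_i=(2p^{j_i})!$ and $j_{i+1}=j_i+L_i$. Let $t\to\infty$ through integers congruent to $-j_J$ modulo $L_J$, and put $T=p^t$. Then $L_i\mid t+j_i$ for all $i\le J$. So for $q_i=p^{j_i}T$, the number $q_i-1$ is divisible by every $k\in(p^{j_i},2p^{j_i})$ coprime to $p$. There are at least $p^{j_i}/2$ such $k$.

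The orders $(q_i-1)/k$ are less than $T$. They are distinct for large $t$, because $(q_i-1)k'=(q_{i'}-1)k$ implies $k\equiv k'\pmod T$. By \eqref{eq:jac} each of them contributes at least $T/(8p^{j_i})-o(T)$ points. Hence $c(T)\ge(J/16-o(1))T$, and $J$ is arbitrary.\end{proof}

\appendix
\section{Sums of independent vectors}
For $p=2$ the following statement is due to Cohen and Zakharov \cite{CZ}. We follow their idea of treating all doubling exponents by the entropy method, and use the square array of \cite{GGMT} to cover odd $p$. Random vectors take values in arbitrary $\mathbb F_p$-vector spaces, and the base of the logarithm is immaterial.

\begin{proposition}\label{prop:CZ}For each $\varepsilon>0$ there is $L$ with the following property. If $A,A'$ are independent and identically distributed vectors, then some subspace $V$ satisfies $\log\#V\le LH(A)$ and $H(\pi_VA|A-A')\le\varepsilon H(A)$.\end{proposition}

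We use this immediate consequence of \cite[Theorem 1.3]{GGMT}.

\begin{theorem}\label{thm:PFR}Let $X,X'$ be independent and identically distributed, and let $\Delta=H(X-X')-H(X)$. Then some subspace $V$ satisfies $H(\pi_VX)=O(\Delta)$ and $\log\#V\le H(X)+O(\Delta)$.\end{theorem}

Call $X$ \emph{$\kappa$-evasive} if $H(X|\pi_VX)\le\kappa\log\#V$ for all finite subspaces $V$. Given vectors $X_i$, let $V$ minimize $\sum H(\pi_VX_i)+\kappa\log\#V$. Comparison with $0$ and with larger subspaces shows that
\begin{equation}\label{eq:min}\log\#V\le\kappa^{-1}\sum H(X_i)\quad\text{and all }\pi_VX_i\text{ are $\kappa$-evasive.}\end{equation}
Fix a multiple $q$ of $2p$. Consider the infimum of $H(\sum X_i)/\sum H(X_i)$ over independent $\kappa$-evasive vectors $X_1,\dots,X_q$ which are not all constant. Let $\lambda\in[1/q,1]$ be its limit as $\kappa\to0$.

In the next two lemmas all objects vary along a sequence, as does the base of the logarithm. A random subspace $V$ is \emph{small} if $\mathbb E\log\#V=O(1)$. A vector $Y$ is \emph{evasive} if $H(Y)=O(1)$ and $H(Y|\pi_VY)=o(1)$ for every small deterministic $V$. By Markov's inequality, the same then holds conditionally on any small random $V$ independent of $Y$. A $q$-tuple of evasive vectors is an evasive vector, as one sees by projecting $V$ to the factors.

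\begin{lemma}\label{lem:cond}Let $(Y_j,W_j)$, $1\le j\le q$, be independent pairs with $Y_j$ evasive. Let $U_j$ be a small subspace determined by $W_j$. Put $Y=(Y_j)$, $W=(W_j)$ and $\Sigma=\sum Y_j$. Then
$$H(Y|\Sigma,W)\le(1-\lambda)\sum_jH(\pi_{U_j}Y_j|W_j)+o(1).$$\end{lemma}
\begin{proof}Fix $\varepsilon>0$. For each value of $W$, apply \eqref{eq:min} modulo $\sum U_j$, with a sufficiently small fixed $\kappa$. We get a small $V\supset\sum U_j$, determined by $W$, with
$$H\bigl((\pi_VY_j)_j\,\big|\,\pi_V\Sigma,W\bigr)\le(1-\lambda+\varepsilon)\sum_jH(\pi_{U_j}Y_j|W_j).$$
It remains to show that $H(Y|(\pi_VY_j)_j,\Sigma,W)=o(1)$.

Fix $\kappa'>0$. By \eqref{eq:min} there is a small $V_j$, determined by $W_j$, such that $\pi_{V_j}Y_j$ is $\kappa'$-evasive for each value of $W_j$. Then $H(\pi_{V_j}Y_j|\pi_VY_j,W)\le\kappa'\mathbb E\log\#V$. The variables $\Sigma$ and $\pi_{V_i}Y_i$, $i\ne j$, determine $Y_j$ modulo $\sum_{i\ne j}V_i$. This subspace is small and independent of $Y_j$, and $Y_j$ is evasive. So the entropy in question is at most $q\kappa'\mathbb E\log\#V+o(1)$. Let $\kappa'\to0$.\end{proof}

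\begin{lemma}\label{lem:lambda}We have $\lambda\ge1-1/q$.\end{lemma}
\begin{proof}Assume $\lambda<1$. Call a tuple $X=(X_i)_{i\in\mathbb Z/q\mathbb Z}$ of independent evasive vectors \emph{extremal} if $H(X)\gg1$ and $H(\sum X_i)=\lambda H(X)+o(1)$. Such tuples exist by the definition of $\lambda$, after normalizing $H(X)=1$. The sum of an extremal tuple is evasive: for small deterministic $V$, Lemma \ref{lem:cond} applied to the $\pi_VX_i$ gives $H(\pi_V\sum X_i)\ge\lambda H(X)-o(1)$.

Take independent vectors $X_{ij}$ distributed like $X_{i+j}$. Let $Y_j$ be the $j$-th column and $C_j$ its sum, and put $Y=(Y_j)$ and $C=(C_j)$. Let $R=(R_i)=\sum_jY_j$ be the vector of row sums and $S$ the total sum. Let $W_j,U_j$ be as in Lemma \ref{lem:cond}, where $W_j$ determines $C_j$ and $I(Y_j;W_j|C_j)=o(1)$. Two applications of that lemma give, up to errors $o(1)$,
\begin{align*}(1-\lambda)H(Y)=H(Y|R)&=H(C|R)+H(Y|R,C)\le H(C|S)+H(Y|R,W)\\
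&\le(1-\lambda)\Bigl(H(C)+\sum_jH(\pi_{U_j}Y_j|W_j)\Bigr)\le(1-\lambda)H(Y).\end{align*}
So each step is an equality up to $o(1)$. Since $Y_0$ is distributed like $X$, we conclude:
\begin{enumerate}
\item[(i)] $C$ is extremal;
\item[(ii)] $I(R;C|S)=o(1)$;
\item[(iii)] if $W$ determines $\sum X_i$ and a small subspace $U$, and $I(X;W|\sum X_i)=o(1)$, then $H(\pi_UX|W)=(1-\lambda)H(X)+o(1)$.
\end{enumerate}

By (i) we may assume that the $X_i$ are identically distributed. Then $R$ is extremal too. By symmetry, (ii) holds for any two of the three families of row sums, column sums and sums along the lines $i+j=\text{const}$. As $p\mid q$, we can define
$$S_1=\sum iX_{ij},\qquad S_2=\sum jX_{ij},\qquad S_3=-\sum(i+j)X_{ij}.$$
They have sum zero, and any two have mutual information $o(1)$ given $S$. So there is $z$ such that, given $S$, each has entropy $z+o(1)$ and each pair has entropy $2z+o(1)$.

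Let $(S_1',S_2')$ be a copy of $(S_1,S_2)$ over $(S,S_3)$. Since $S_1-S_1'=S_2'-S_2$, (E1) gives
$$H(S_1-S_1'|S,S_3)\le4z-3z+o(1)=H(S_1|S,S_3)+o(1).$$
Apply Theorem \ref{thm:PFR} for each value of $(S,S_3)$. We get a small $V$, determined by $(S,S_3)$, with $H(\pi_V\sum iR_i|S,S_3)=o(1)$. Note also that $I(R;S_3|S)=o(1)$.

Permuting the rows gives, for each permutation $\tau$ of $\mathbb Z/q\mathbb Z$, a variable $W_\tau$ in place of $S_3$ and a subspace $V_\tau$ with the same properties for $\sum\tau(i)R_i$. Realize the $W_\tau$ independently given $R$. Put $W=(S,(W_\tau)_\tau)$ and $V^*=\sum V_\tau$. Then $I(R;W|S)=o(1)$ by (E2). Each $R_i-R_0$ is a difference of two of the sums $\sum\tau(i)R_i$, so $H(\pi_{V^*}(R_i-R_0)|W)=o(1)$. Now apply (iii) to the extremal tuple $R$, with $U=(V^*)^q$. It gives $(1-\lambda)qH(R_0)\le H(R_0)+o(1)$, which proves the lemma.\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:CZ}]Take $q\ge4/\varepsilon$. By Lemma \ref{lem:lambda} there is $\kappa>0$ for which the infimum defining $\lambda$ is at least $1-2/q$. Apply \eqref{eq:min} to $A$, so that $\log\#V\le H(A)/\kappa$ and $\pm\pi_VA$ are $\kappa$-evasive. An alternating sum of $q$ independent copies of $\pi_VA$ then has entropy at least $(q-2)H(\pi_VA)$. Its entropy is also at most $\frac q2H(\pi_V(A-A'))$. Therefore
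$$H(\pi_VA|A-A')\le2H(\pi_VA)-H(\pi_V(A-A'))\le\frac4qH(A).\qedhere$$\end{proof}

\end{document}
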